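# Polynomials in free random variables create no singular continuous spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be a self-adjoint noncommutative polynomial involving at least two variables. Evaluate it at free self-adjoint variables with arbitrary infinitely supported laws, possibly singular or unbounded. We prove that the resulting law has a locally bounded density outside a finite set. This extends Belinschi's theorem on the absence of a singular continuous part from $x_1+x_2$ to every such polynomial. For matrix polynomials and unrestricted laws, we identify the singular continuous part. We also prove the Charlesworth–Shlyakhtenko finite entropy conjecture for free tuples. The proof rests on an a priori bound for the subordination equations with matrix coefficients.

## 1. Introduction

Throughout, $(\mathcal M,\tau)$ is a von Neumann algebra with a faithful normal tracial state. The variables $x_1,\dots,x_d$ are freely independent self-adjoint operators affiliated with $\mathcal M$, with laws $\mu_1,\dots,\mu_d$. For a self-adjoint noncommutative polynomial $p$, let $\mu_p$ be the law of $p(x_1,\dots,x_d)$. We study the Lebesgue decomposition of $\mu_p$.

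### Previous results

- **Sums and products.** Belinschi [5] proved that $\mu_1\boxplus\mu_2$ has no singular continuous part if neither measure is a point mass. See Arizmendi, Hasebe and Kitagawa [3] for multiplicative convolution.
- **Atoms.** Shlyakhtenko and Skoufranis [23] proved that atomless variables give an atomless $\mu_p$ when $p$ is nonconstant. Atoms in general were studied by Belinschi, Bercovici and Liu [6] and characterized by Arizmendi, Cébron, Speicher and Yin [2]. The latter describe questions about densities as "out of reach".
- **Algebraic laws.** If the $\mu_j$ are compactly supported with algebraic Cauchy transforms, then $\mu_p$ has an algebraic Cauchy transform, hence no singular continuous part. This is due to [23] for semicircular variables and to Anderson [1] in general.
- **Regular tuples, not necessarily free.** Assuming a dual system, Charlesworth and Shlyakhtenko [12] proved that $\mu_p$ is not purely singular. They obtained absolute continuity when $p$ is homogeneous in each variable. Assuming finite free Fisher information, Banna and Mai [4] proved that the distribution function of $\mu_p$ is Hölder continuous.
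- **Entropy.** It is conjectured in [12] that a nonconstant self-adjoint polynomial in a tuple of finite free entropy has finite free entropy. This was proved for free algebraic variables [12] and under finite free Fisher information [4].

To my knowledge, absolute continuity for general $p$ was open even for free variables with bounded densities.

### New results

**Theorem A.** *Suppose that no $\mu_j$ is finitely supported and that $p=p^*$ involves at least two variables. There is a finite set $\mathcal E\subset\mathbb R$ such that $\mu_p$ has a locally bounded density $\rho$ on $\mathbb R\setminus\mathcal E$. For some $\alpha$, we have $\rho(t)=O(|t-t_0|^{-\alpha})$ near each $t_0\in\mathcal E$.*

*In particular, $\mu_p$ has finitely many atoms and no singular continuous part. If the $\mu_j$ are atomless, then $\mu_p$ is absolutely continuous.*

Neither hypothesis can simply be dropped. The polynomial $x_1$ has law $\mu_1$, and so does $x_2x_1x_2$ when $x_2^2=1$. The set $\mathcal E$ is needed already for $(x_1+x_2)^2$ in semicircular variables.

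The next theorem places no restriction on the laws. We regard measures on $\mathbb R$ as measures on $\mathbb C$.

**Theorem B.** *Let $P$ be a self-adjoint $m\times m$ matrix of polynomials, and let $\mu_P$ be the law of $P(x)$ for the normalized trace. Every real point outside a finite set is the centre of a disc $\Omega$ in which*
$$m\,\mu_P(I)=\int_I\rho(t)\,dt+\sum_b\mu_{j_b}(\sigma_b(I))\qquad(I\subset\Omega\cap\mathbb R\text{ Borel}).\tag{1}$$
*Here $\rho\ge0$ is bounded, the sum is finite, and the $\sigma_b$ are injective holomorphic algebraic functions on $\Omega$. In particular, if no $\mu_j$ has a singular continuous part, then $\mu_P$ has none.*

For a bounded variable with law $\mu$, the free entropy $\chi$ equals $\iint\log|s-t|\,d\mu(s)\,d\mu(t)$ plus a constant.

**Theorem C.** *Let the $x_j$ be bounded and let $p=p^*$ be nonconstant.*

1. *If $\chi(x_j)>-\infty$ for all $j$, then $\chi(p(x))>-\infty$.*
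2. *If the $\mu_j$ have Hölder continuous distribution functions and $p$ involves at least two variables, then $\mu_p$ has a density in $L^q$ for some $q>1$.*

By subadditivity of free entropy, part 1 proves the conjecture of [12] for all free tuples. We do not treat non-free tuples. Nor do we prove analyticity of the density, which is known for sums [5].

### Method

Davis, Jekel and Wang [15] define convolutions of arbitrary laws by a fixed-point equation for $K$-transforms along the branches of a tree. For the tree of alternating words, their equation reads
$$\omega_j=z-\sum_{i\ne j}K_{\mu_i}(\omega_i).$$
They solve it with the Earle–Hamilton theorem and turn a priori bounds on the solution into equicontinuity, without moment assumptions.

We use this subordination equation with matrix coefficients and, like them, solve it with the Earle–Hamilton theorem. Their bounds hold far from the real axis. Our main new estimate, Proposition 2, holds up to the spectrum for matrices satisfying a rank condition, and it gives equicontinuity of regularized log-determinants. We then factor $z-P$ into such matrices and one-variable terms.

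Several ingredients have precedents. The subordination identity (2) is known [24, 7], and formulas related to (3) appear in [14, 21]. The functional in Section 3 is modelled on Gurvits's capacity [20], which Mai and Speicher [22] related to determinants of matrix semicircular elements. The rank condition and the splitting along critical subspaces come from Brascamp–Lieb theory [8]. Irreducible blocks of pencils are used for semicircular Brown measures in [13], and generic factorization of $p-z$ is studied in [25].

### Notation and standard facts

On matrices over $\mathcal M$, put $E=\mathrm{id}\otimes\tau$ and $\operatorname{Tr}=\operatorname{tr}\circ E$, where $\operatorname{tr}$ is the unnormalized matrix trace. Put $\|T\|_2^2=\operatorname{Tr}T^*T$. Let $\mathcal M_j=W^*(x_j)$, and let $E_j$ be the trace-preserving conditional expectation onto matrices over $\mathcal M_j$. For a bounded square matrix $T$, define
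$$\ell_\varepsilon(T)=\tfrac12\operatorname{Tr}\log(\varepsilon+TT^*),\qquad \ell(T)=\lim_{\varepsilon\downarrow0}\ell_\varepsilon(T).$$
Thus $\ell$ is the logarithm of the Fuglede–Kadison determinant.

**(F1)** The function $\ell$ is additive on products and on the diagonal blocks of a block triangular matrix. It is subharmonic along holomorphic families [19, 11].

**(F2)** For affiliated $T$, put $n_T(v)=\operatorname{Tr}1_{(v,\infty)}(|T|)$. Both $n_{S+T}(v+w)$ and $n_{ST}(vw)$ are at most $n_S(v)+n_T(w)$. The rank $n_T(0)$ does not increase under multiplication. The distribution functions of self-adjoint $S,T$ differ by at most the rank of $S-T$ [17, 9].

**(F3)** If the $x_j$ are bounded and atomless and $p=p^*$ is nonconstant, then $\mu_p$ is atomless [23, 12].

## 2. The branch equations

**Lemma 1.** *Let $A_j\in M_N(\mathcal M_j)$ be positive and let $\varepsilon>0$. Put $S=\varepsilon+\sum_jA_j$, $G=E[S^{-1}]$ and $F=G^{-1}$. There are matrices $\omega_j\in M_N(\mathbb C)$ with $\varepsilon\le\omega_j\le F$ such that*
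$$E_j[S^{-1}]=r_j:=(\omega_j+A_j)^{-1},\tag{2}$$
$$\operatorname{Tr}\log S=\sum_j\operatorname{Tr}\log(\omega_j+A_j)-(d-1)\log\det F.\tag{3}$$

*Proof.* **The fixed point.** For $\operatorname{Re}\omega>0$, put
$$\mathcal K_j(\omega)=\big(E[(\omega+A_j)^{-1}]\big)^{-1}-\omega .$$
Write $A_j=\begin{pmatrix}a&b^*\\ b&c\end{pmatrix}$ on $\mathbb C^N\otimes L^2(\mathcal M_j)=\mathbb C^N\oplus(\mathbb C^N\otimes1^\perp)$. Schur's formula gives $\mathcal K_j(\omega)=a-b^*(\omega+c)^{-1}b$. Hence $\|\mathcal K_j(\omega)\|\le\|A_j\|+2\|A_j\|^2/\varepsilon$ when $\operatorname{Re}\omega>\varepsilon/2$. With $\eta=-(\omega+c)^{-1}b\xi$, we have
$$\langle\mathcal K_j(\omega)\xi,\xi\rangle=\langle A_j(\xi,\eta),(\xi,\eta)\rangle+\langle\omega\eta,\eta\rangle ,$$
so $\operatorname{Re}\mathcal K_j(\omega)\ge0$.

For large $R$, the holomorphic map
$$(\omega_j)_j\longmapsto\Big(\varepsilon+\sum_{i\ne j}\mathcal K_i(\omega_i)\Big)_j$$
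therefore sends the bounded domain $\{\operatorname{Re}\omega_j>\varepsilon/2,\ \|\omega_j\|<R\}$ into a subset at positive distance from its boundary. By the Earle–Hamilton theorem [16], the iterates of such a map converge to a fixed point. The iterates of $(\varepsilon,\dots,\varepsilon)$ are Hermitian, so the fixed point $(\omega_j)$ is Hermitian.

Put $K_j=\mathcal K_j(\omega_j)\ge0$, and for now define $F=\varepsilon+\sum_jK_j$. Then $\omega_j=F-K_j$ and $E[r_j]=F^{-1}$.

**Summation over the tree.** Put $u_j=r_jF-1$, so that $E[u_j]=0$. Since $r_j\omega_jr_j\le r_j$,
$$E[u_j^*\omega_ju_j]=F\,E[r_j\omega_jr_j]\,F-\omega_j\le K_j.$$
For a word $w=j_1\cdots j_k$ with distinct consecutive letters, let $u_w=u_{j_1}\cdots u_{j_k}$, with $u_\emptyset=1$. By freeness, the $u_w$ are orthogonal in $L^2$.

For $k\ge1$, let $a_k=\sum_{|w|=k}\operatorname{Tr}(u_w^*\omega_{j_1}u_w)\ge0$. Freeness and the identity $\sum_{i\ne j}K_i=\omega_j-\varepsilon$ give
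$$a_{k+1}=\sum_{|w|=k}\sum_{i\ne j_1}\operatorname{Tr}\big(u_w^*E[u_i^*\omega_iu_i]u_w\big)\le a_k-\varepsilon\sum_{|w|=k}\|u_w\|_2^2 .$$
Thus $\Sigma=\sum_wu_w$ converges in $L^2$.

Let $\Sigma_j$ be the sum over words not beginning with $j$. Then $\Sigma=(1+u_j)\Sigma_j$ for each $j$, and $\Sigma=1+\sum_ju_j\Sigma_j$. Also $S=F+\sum_j(A_j-K_j)$ and $(A_j-K_j)(1+u_j)=-Fu_j$. Therefore
$$S\Sigma=F\Sigma-F\sum_ju_j\Sigma_j=F.$$
By freeness, $E_j[\Sigma]=1+u_j$. This proves (2) and shows that $F=G^{-1}$.

**The determinant.** By (2), the $\omega_j$ are smooth in $\varepsilon$. Since $\sum_j\omega_j=(d-1)F+\varepsilon$, the $\varepsilon$-derivative of the right side of (3) is
$$\sum_j\operatorname{tr}(G\omega_j')-(d-1)\operatorname{tr}(GF')=\operatorname{tr}G.$$
This is also the derivative of the left side. As $\varepsilon\to\infty$ the $K_j$ stay bounded, so both sides equal $N\log\varepsilon+o(1)$. ∎

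## 3. An a priori bound up to the spectrum

Consider a square matrix
$$L=[L_1(x_1),\dots,L_d(x_d)],$$
where each $L_j$ is a bounded Borel function with values in $\mathbb C^{N\times n_j}$, and $\sum_jn_j=N$. Thus each column depends on only one variable. We allow $n_j=0$.

Let $\operatorname{rk}_\delta$ denote the number of singular values that are at least $\delta$. For $\delta,\gamma\in(0,1]$, call $L$ **$(\delta,\gamma)$-stable** if $\delta^2\le L_j(s)^*L_j(s)\le\delta^{-2}$ for $\mu_j$-almost every $s$, and
$$\sum_j\int\operatorname{rk}_\delta(\Pi L_j(s))\,d\mu_j(s)\ge\operatorname{rk}\Pi+\gamma\tag{4}$$
for every orthogonal projection $\Pi\ne0,1$ on $\mathbb C^N$.

**Proposition 2.** *Let $L$ be $(\delta,\gamma)$-stable. Put $\kappa=(3(d+1)\delta^{-4})^{N/\gamma}$ and $\Lambda=2N\sqrt\kappa/\delta$.*

*(a) For $0<\varepsilon\le1$ and every bounded $\dot L=[\dot L_1(x_1),\dots,\dot L_d(x_d)]$ of the same shape,*
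$$\Big|\frac{d}{dt}\ell_\varepsilon(L+t\dot L)\big|_{t=0}\Big|\le\Lambda\sum_j\|\dot L_j(x_j)\|_2 .$$

*(b) For $0<v\le1$, we have $\operatorname{Tr}1_{[0,v]}(|L|)\le\Lambda v$. In particular, $\ell(L)>-\infty$.*

*Proof.* Fix $0<\varepsilon\le1$ and apply Lemma 1 with $A_j=L_jL_j^*$, so that $S=\varepsilon+LL^*$. Let $g_1\ge\dots\ge g_N>0$ be the eigenvalues of $G$. The main step is the bound
$$g_1/g_N\le\kappa,\tag{5}$$
which is independent of $\varepsilon$. We prove it by estimating
$$\Psi=\sum_j\int\log\det\big(L_j(s)^*GL_j(s)\big)\,d\mu_j(s)-\log\det G$$
from both sides.

**Upper bound.** Put $M_j(s)=G^{1/2}(\omega_j+L_j(s)L_j(s)^*)G^{1/2}$. By (2), $\int M_j^{-1}d\mu_j=1$. The product of the $n_j$ largest eigenvalues of $M_j$ is at least $\det(L_j^*GL_j)$. Applying $\log\lambda\ge1-1/\lambda$ to the other eigenvalues gives
$$\log\det M_j\ge\log\det(L_j^*GL_j)+N-n_j-\operatorname{tr}M_j^{-1}.$$
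Integrate, sum over $j$, and use (3):
$$2\ell_\varepsilon(L)=\sum_j\int\log\det M_j\,d\mu_j-\log\det G\ge\Psi-N.$$
Since $S\le(d+1)\delta^{-2}$, we obtain
$$\Psi\le N+N\log\big((d+1)\delta^{-2}\big).\tag{6}$$

**Lower bound.** Let $\Pi_k$ project onto the first $k$ eigenvectors of $G$, and put $q_{jk}(s)=\operatorname{rk}_\delta(\Pi_kL_j(s))$. These integers are nondecreasing in $k$, with $q_{j0}=0$ and $q_{jN}=n_j$. Since $G\ge g_k\Pi_k$, the matrix $L_j^*GL_j$ has at least $q_{jk}$ eigenvalues that are at least $\delta^2g_k$. Hence
$$\begin{aligned}\log\det(L_j^*GL_j)&\ge\sum_{k=1}^N(q_{jk}-q_{j,k-1})\log(\delta^2g_k)\\&=n_j\log(\delta^2g_N)+\sum_{k<N}q_{jk}\log\frac{g_k}{g_{k+1}}.\end{aligned}$$
On the other hand, $\log\det G=N\log g_N+\sum_{k<N}k\log(g_k/g_{k+1})$. So (4) yields
$$\Psi\ge2N\log\delta+\gamma\log(g_1/g_N).$$
Together with (6), this proves (5).

**Proof of (a).** Using $\omega_j\le F$ and $r_j\omega_jr_j\le r_j$, we get
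$$\|\omega_jr_j\|_2^2\le\|F\|\operatorname{Tr}(r_j\omega_jr_j)\le\|F\|\operatorname{tr}G\le N\kappa .$$
Since $L_j^*r_j=(L_j^*L_j)^{-1}L_j^*(1-\omega_jr_j)$, it follows that $\|L_j^*r_j\|_2\le2\sqrt{N\kappa}/\delta\le\Lambda$. By (2), the derivative in (a) equals
$$\operatorname{Re}\sum_j\operatorname{Tr}(L_j^*S^{-1}\dot L_j)=\operatorname{Re}\sum_j\operatorname{Tr}(L_j^*r_j\dot L_j).$$
Now apply the Cauchy–Schwarz inequality.

**Proof of (b).** Take the trace of $S^{-1}S=1$. Using (2) and $\omega_j^{-1}\ge G\ge g_N$, we find
$$\varepsilon\operatorname{tr}G=\sum_j\operatorname{Tr}(1_{n_j}-L_j^*r_jL_j)=\sum_j\operatorname{Tr}\big[(1+L_j^*\omega_j^{-1}L_j)^{-1}\big]\le\frac N{\delta^2g_N}\le\frac{N^2\kappa}{\delta^2\operatorname{tr}G}.$$
Thus $\operatorname{tr}G\le\Lambda/(2\sqrt\varepsilon)$. With $\varepsilon=v^2$, this gives $\operatorname{Tr}1_{[0,v]}(|L|)\le2v^2\operatorname{tr}G\le\Lambda v$. ∎

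## 4. Algebraic reduction

Let $\Bbbk\supseteq\mathbb C$ be an algebraically closed field. Define a set $X_j$ and a ring $R_j$ of functions on it as follows.

- If $\mu_j$ is finitely supported, let $X_j$ be its support and let $R_j=\Bbbk^{X_j}$.
- Otherwise, let $X_j=\mathbb C$ and $R_j=\Bbbk[s]$.

A **system** of size $N$ is a matrix $B=[B_1,\dots,B_d]$ with $B_j\in R_j^{N\times n_j}$ and $\sum_jn_j=N$. It is **irreducible** if
$$\sum_j\max_{s\in X_j}\operatorname{rk}(QB_j(s))>\operatorname{rk}Q\tag{7}$$
for every matrix $Q$ over $\Bbbk$ with $N$ columns and $0<\operatorname{rk}Q<N$.

It is **reduced** if each $B_j$ has a left inverse over $R_j$ and, when $X_j=\mathbb C$, the leading coefficient vectors of the columns of $B_j$ are linearly independent. This is the notion of a minimal polynomial basis [18].

For a reduced system over $\mathbb C$, define $\widehat B_j=B_j$ if $X_j$ is finite. Otherwise, obtain $\widehat B_j$ by dividing each column of degree $k$ by $(s+i)^k$. In the second case, $\widehat B_j$ extends continuously to the compact space $\mathbb R\cup\{\infty\}$ and has full column rank everywhere on it.

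**Lemma 3.**

1. *For every system $L$, there are $T\in GL_N(\Bbbk)$ and $U_j\in GL_{n_j}(R_j)$ such that $[TL_1U_1,\dots,TL_dU_d]$, after a column permutation, is block upper triangular with irreducible systems as diagonal blocks.*
2. *Let $B'$ be irreducible, with each $B_j'$ injective on $R_j^{n_j}$. Then $B_j'=B_jD_j$, where $B$ is irreducible and reduced. Here $D_j=1$ if $X_j$ is finite, and otherwise $D_j$ is a square polynomial matrix with $\det D_j\ne0$.*

*Proof.* (1) Suppose (7) fails for some $Q$ of rank $k$. We may assume that $Q$ has $k$ rows. Choose integers $k_j$ with
$$\max_s\operatorname{rk}(QL_j(s))\le k_j\le n_j,\qquad\sum_jk_j=k.$$
There is $U_j\in GL_{n_j}(R_j)$ such that the first $n_j-k_j$ columns of $QL_jU_j$ vanish. For finite $X_j$, choose it pointwise. Otherwise use column reduction over the principal ideal domain $\Bbbk[s]$, noting that the maximal rank is the rank over $\Bbbk(s)$.

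Take $T$ with last $k$ rows equal to $Q$, and move these $N-k$ columns to the left. The result is block upper triangular, with diagonal blocks that are systems of sizes $N-k$ and $k$. Induct on the size.

(2) For finite $X_j$, injectivity gives a pointwise left inverse. For $X_j=\mathbb C$, the module $\Bbbk[s]^N\cap B_j'\Bbbk(s)^{n_j}$ has torsion-free quotient in $\Bbbk[s]^N$. It is therefore a free direct summand of rank $n_j$. Let the columns of $B_j$ be a basis of it with minimal sum of degrees. Then $B_j$ has a left inverse, and $B_j'=B_jD_j$ with $\det D_j\ne0$.

A linear relation among the leading vectors would allow a unimodular column operation lowering the largest degree involved. This contradicts minimality, so $B$ is reduced. Ranks over $\Bbbk(s)$ are unchanged, so $B$ is irreducible. ∎

**Linearization.** Elementary row and column operations transform $\begin{pmatrix}a&b\\c&1\end{pmatrix}$ into $\operatorname{diag}(a-bc,1)$. Using this repeatedly to split monomials (Higman's trick), we replace $z-P$ by a pencil $a_0(z)+\sum_ja_jx_j$. Apply it once more, with
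$$a=a_0(z),\qquad b=(a_1x_1,\dots,a_dx_d),\qquad c=-(1,\dots,1)^{\mathsf T}.$$
Each column now involves at most one variable. Assign the constant columns to $x_1$. We obtain a system $L(z)$ with
$$L(z;x)=V\operatorname{diag}(z-P(x),1)\,V',\tag{8}$$
where $V,V'$ are products of unipotent triangular matrices over $\mathbb C[z]\langle x_1,\dots,x_d\rangle$.

## 5. Stability outside a finite set

### The factorization

Let $\mathbb K$ be the algebraic closure of $\mathbb C(z)$, and apply Lemma 3(1) to $L(z)$ over $\mathbb K$. For each scalar point $s\in\prod_jX_j$, the determinant $\det L(z;s)=\det(z-P(s))$ is nonzero in $\mathbb K$. So every diagonal block is invertible at every such point, and Lemma 3(2) applies.

The diagonal blocks thus have the form $[B^a_1D^a_1,\dots,B^a_dD^a_d]$. Each $B^a$ is irreducible, reduced, and invertible at every $s\in\prod_jX_j$. For $X_j=\mathbb C$, factor
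$$\prod_a\det D_j^a(s)=c_j\prod_{b:\,j_b=j}(s-\sigma_b),\qquad c_j\in\mathbb K^\times,\quad\sigma_b\in\mathbb K.\tag{9}$$
The left side has no zero in $\mathbb C$, so each $\sigma_b$ is a nonconstant algebraic function of $z$.

### Test sets

The following choices handle the atoms of the $\mu_j$. Let $N$ be the size of $L$. Let $e\ge1$ be an integer bounding the sum of the column degrees of every $B^a_j$ with $X_j=\mathbb C$.

Choose $\beta\in(0,1/2)$ such that each point of a finite $X_j$ has mass at least $\beta$, and such that any $e$ points have $\mu_j$-mass at most $1-2\beta$ when $X_j=\mathbb C$. The second requirement can be met because such a $\mu_j$ is not finitely supported. Put $\eta=\beta/(2N)$.

We construct nonempty finite sets $\Theta_j\subset X_j\cap\mathbb R$ and families $\mathcal Z_j$ of compact sets with
$$\mu_j(Z)\ge\beta,\qquad\mu_j(Z\cup\Theta_j)\ge1-\eta\qquad(Z\in\mathcal Z_j).\tag{10}$$
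For finite $X_j$, take $\Theta_j=X_j$ and let $\mathcal Z_j$ consist of its singletons.

Otherwise, let $\Theta_j$ contain all atoms of mass at least $\eta/(4e)$. Choose a compact interval $J_j\supset\Theta_j$ of mass at least $1-\eta/2$. Choose $r>0$ so small that every interval of length $r$ contains at most one point of $\Theta_j$ and has mass at most $\eta/(2e)$ outside $\Theta_j$. Let $\mathcal Z_j$ consist of the sets obtained from $J_j$ by removing $e$ open intervals of length $r$. The complement of such a set contains at most $e$ points of $\Theta_j$ and has mass at most $\eta$ outside $\Theta_j$. This gives (10).

### Specialization

Any finitely many elements of $\mathbb K$ are regular functions on an algebraic curve $Y$ that is a finite unramified covering $\pi:Y\to\mathbb C\setminus\mathcal E$, for some finite set $\mathcal E$. Choose $Y$ for the following elements:

- the coefficients of $T^{\pm1}$, $U_j^{\pm1}$, $B_j^a$ and $D_j^a$;
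- the coefficients of left inverses of the $B_j^a$ and of their leading coefficient matrices;
- the elements $c_j^{\pm1}$, $\sigma_b$ and $(d\sigma_b/dz)^{-1}$;
- the entries of $B^a(s)^{-1}$ for $s\in\prod_j\Theta_j$;
- the coefficients of the following certificates of irreducibility.

To construct the certificates, normalize $Q$ in (7) to have $k$ rows and an identity matrix in $k$ specified columns. For integers $k_j\ge0$ with $\sum_jk_j\le k$, the conditions $\operatorname{rk}(QB_j^a(s))\le k_j$ on $X_j$ form finitely many polynomial equations in the entries of $Q$. They have no solution over $\mathbb K$. By the Nullstellensatz, $1$ is a polynomial combination of these equations. We include such an identity for each of the finitely many choices.

All these identities specialize at every $y\in Y$. Hence $B^a(y)$ is an irreducible reduced system over $\mathbb C$, with unchanged column degrees, and it is invertible on $\prod_j\Theta_j$.

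Call $\delta\in(0,1]$ **admissible at $y$** if each block $B=B^a(y)$, with column counts $n_j$, has the following two properties.

**(i)** On $X_j\cap\mathbb R$, we have $\delta^2\le\widehat B_j^*\widehat B_j\le\delta^{-2}$ and $\|\partial_z\widehat B_j\|\le\delta^{-1}$.

**(ii)** For each orthogonal projection $\Pi\ne0,1$, of rank $k$, there are sets $Z_j\in\mathcal Z_j$ and integers $0\le k_j\le k_j'\le n_j$ such that
$$\sum_jk_j\ge k,\qquad\sum_jk_j'\ge k+1,$$
and $\operatorname{rk}_\delta(\Pi\widehat B_j)$ is at least $k_j$ on $\Theta_j$ and at least $k_j'$ on $Z_j$.

Any positive number smaller than an admissible one is also admissible.

**Lemma 4.**

1. *If $\delta$ is admissible at $y$, then every $\widehat B^a(y;x)$ is $(\delta,\beta/2)$-stable.*
2. *On each compact subset of $Y$, a single $\delta$ is admissible.*
3. *For each $t_0\in\mathcal E$ there is $\alpha_0>0$ such that $|\pi(y)-t_0|^{\alpha_0}$ is admissible at $y$ whenever $\pi(y)$ is close enough to $t_0$.*

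*Proof.* (1) By (10),
$$\int\operatorname{rk}_\delta(\Pi\widehat B_j)\,d\mu_j\ge(1-\eta)k_j+\beta(k_j'-k_j).$$
The sum over $j$ is at least $(1-\beta)k+\beta(k+1)-\eta N=k+\beta/2$.

(2) Property (i) follows from continuity and full column rank on $Y\times X_j$ or $Y\times(\mathbb R\cup\{\infty\})$, as appropriate.

For (ii), fix $y$ and $\Pi$, and put
$$k_j=\min_{s\in\Theta_j}\operatorname{rk}(\Pi B_j(s)),\qquad k_j'=\max_{s\in X_j}\operatorname{rk}(\Pi B_j(s)).$$
Invertibility on $\prod_j\Theta_j$ gives $\sum_jk_j\ge k$. Irreducibility gives $\sum_jk_j'\ge k+1$.

If $X_j=\mathbb C$, the minors of $\Pi B_j$ have degree at most $e$, so the rank equals $k_j'$ outside at most $e$ points. In both cases, therefore, the rank equals $k_j'$ on some $Z_j\in\mathcal Z_j$. Since $Z_j$ and $\Theta_j$ are compact, the relevant singular values are bounded below on them, uniformly in a neighbourhood of $(y,\Pi)$. The set of projections is compact, so a finite covering proves (2).

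(3) The sets in $\mathcal Z_j$ are described by finitely many real parameters. Admissibility is therefore a first-order condition on $(y,\delta)$ over the reals. By the Tarski–Seidenberg theorem,
$$\phi(v)=\sup\{\delta:\ \delta\text{ is admissible at every }y\text{ with }|\pi(y)-t_0|=v\}$$
is semialgebraic for small $v>0$. It is positive by (2). A positive semialgebraic function exceeds some power of $v$ near $0$ [10, §2.6]. ∎

## 6. Proofs of Theorems B and A

### Proof of Theorem B

Fix $t\in\mathbb R\setminus\mathcal E$. Choose a small disc $\Omega$ centred at $t$ and a branch $y(z)$ of $\pi^{-1}$ on it. We may assume that all $\sigma_b$ are injective on $\Omega$ and that one $\delta$ is admissible throughout $\Omega$. If $t$ is close to $t_0\in\mathcal E$, Lemma 4(3) allows the choice
$$\delta=(|t-t_0|/2)^{\alpha_0}.\tag{11}$$

**Truncation.** Let $\varphi_n$ be a bounded strictly increasing function equal to the identity on $[-n,n]$. Put $x_j^{(n)}=\varphi_n(x_j)$, and mark the corresponding laws with a superscript $(n)$. Then $\mu_j^{(n)}\to\mu_j$ in total variation. Telescoping each monomial and using (F2) shows that the rank of $P(x)-P(x^{(n)})$ tends to zero. So the distribution functions of $\mu_P^{(n)}$ converge uniformly to that of $\mu_P$.

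For large $n$, we have $x_j^{(n)}=x_j$ whenever $X_j$ is finite. By Lemma 4(1) and convergence in total variation, all $\widehat B^a(y(z);x^{(n)})$ with $z\in\Omega$ are $(\delta,\beta/4)$-stable once $n$ is large.

**The potential.** Put
$$h_n(z)=\sum_a\ell\big(\widehat B^a(y(z);x^{(n)})\big).$$
This function is finite by Proposition 2(b) and subharmonic by (F1). Integrate Proposition 2(a) along segments, use (i), and let $\varepsilon\downarrow0$. This shows that $h_n$ is Lipschitz on $\Omega$ with constant
$$\Lambda'=C\delta^{-C},\tag{12}$$
where $C$ does not depend on $n$, $t$ or $\delta$.

Now apply (F1) to (8) and to the triangular factorization. For a bounded square matrix function $f$, we have $\ell(f(x_j^{(n)}))=\int\log|\det f|\,d\mu_j^{(n)}$. Using (9), we obtain
$$m\int\log|z-s|\,d\mu_P^{(n)}(s)=h_n(z)+\sum_b\int\log|s-\sigma_b(z)|\,d\mu_{j_b}^{(n)}(s)+H_n(z).$$
Here $H_n$ collects the contributions of $T$, the $U_j$, the $c_j$ and the powers of $s+i$. It is a constant plus a finite linear combination of terms $\log|g(z)|$, with $g$ holomorphic and nowhere zero. So $H_n$ is harmonic.

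Taking Laplacians gives an identity of measures on $\Omega$:
$$m\,\mu_P^{(n)}=\nu_n+\sum_b\mu^{(n)}_{j_b}(\sigma_b(\cdot)),\qquad\nu_n=\frac1{2\pi}\Delta h_n\ge0.$$
Every term is positive, so $\nu_n$ is carried by $\mathbb R$. Apply the divergence theorem to mollifications of $h_n$. It shows that a disc of radius $v$ with closure in $\Omega$ has $\nu_n$-mass at most $\Lambda'v$. Therefore
$$0\le m\,\mu_P^{(n)}-\sum_b\mu^{(n)}_{j_b}(\sigma_b(\cdot))\le\Lambda'\,\mathrm{Leb}_{\mathbb R}\qquad\text{on }\Omega.$$
Test against nonnegative functions in $C_c(\Omega)$ and let $n\to\infty$. This proves (1), with $0\le\rho\le\Lambda'$.

Finally, suppose no $\mu_j$ has a singular continuous part. Let $I\subset\Omega\cap\mathbb R$ be a Lebesgue null Borel set containing no atom of $\mu_P$. Then $\sigma_b(I)\cap\mathbb R$ is null, and by (1) it contains no atom of $\mu_{j_b}$. Hence $\mu_P(I)=0$. Countably many such discs cover $\mathbb R\setminus\mathcal E$, so $\mu_P$ has no singular continuous part. ∎

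### Proof of Theorem A

Now $m=1$ and every $X_j$ equals $\mathbb C$. We show that no $\sigma_b$ occurs in (9). Suppose that $\sigma=\sigma_b$ does occur, and put $j=j_b$.

For each $z\in\Omega$, our factorizations are identities of matrices over the free algebra. We may therefore evaluate them at any tuple $\xi$ of complex $n\times n$ matrices. If $\sigma(z)$ is an eigenvalue of $\xi_j$, then some $D_j^a(\xi_j)$ is singular. Consequently,
$$\sigma(z)\in\operatorname{spec}\xi_j\quad\Longrightarrow\quad z\in\operatorname{spec}p(\xi).\tag{13}$$

Let $f$ be the one-variable polynomial obtained from $p$ by setting all variables except $x_j$ to zero. Taking $n=1$ in (13) gives $f(\sigma(z))=z$.

If $\xi_j$ has $n$ distinct eigenvalues in the open set $\sigma(\Omega)$, then (13) shows that $p(\xi)$ and $f(\xi_j)$ have the same $n$ distinct eigenvalues. Thus the polynomial identity
$$\operatorname{tr}\big(p(\xi)^2\big)=\operatorname{tr}\big(f(\xi_j)^2\big)$$
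holds on a nonempty open set of tuples, and hence for all tuples.

For Hermitian tuples, the left side is the squared Hilbert–Schmidt norm of $p(\xi)$. With $\xi_j$ fixed, $p(\xi)$ is therefore a bounded polynomial function of the other Hermitian matrices, so it is constant in them. Hence $p(\xi)=f(\xi_j)$ for Hermitian tuples of every size, and by complexification for all tuples. No nonzero polynomial vanishes on matrices of every size, so $p=f(x_j)$. This contradicts the hypothesis.

The sum in (1) is thus empty, and $\mu_p$ has a locally bounded density off $\mathcal E\cap\mathbb R$. The power bound follows from (11) and (12).

If the $\mu_j$ are atomless, so are the $\mu_j^{(n)}$. By (F3), the distribution function of $\mu_p$ is then a uniform limit of continuous functions. So $\mu_p(\mathcal E)=0$, and $\mu_p$ is absolutely continuous. ∎

## 7. Proof of Theorem C

In this section the $x_j$ are bounded and atomless, as each hypothesis of Theorem C implies. We must control the mass near the exceptional points. Put
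$$\mathcal Q(v)=\max_j\sup_t\mu_j([t-v,t+v]).$$

**Lemma 5.** *For nonconstant $p=p^*$ and $t_0\in\mathbb R$, there are $C,\theta>0$ such that, for small $v>0$,*
$$\mu_p([t_0-v,t_0+v])\le Cv^\theta+C\mathcal Q(v^\theta).$$

*Proof.* By (F3) and (8), $L(t_0;x)$ is invertible over the algebra of affiliated operators. Apply Lemma 3(1) to $L(t_0)$, now over $\Bbbk=\mathbb C$.

An injective square matrix over a finite von Neumann algebra has an affiliated inverse. The first diagonal block is injective, hence invertible, and by induction so are the others. Each group of columns of a block therefore has full rank over $\mathbb C(s)$. So Lemma 3(2) writes the blocks as $[B_1^aD_1^a,\dots,B_d^aD_d^a]$.

Each $\widehat B^a(x)$ is $(\delta,1/2)$-stable for some $\delta$. Indeed, $\Pi\widehat B_j^a(s)$ has maximal rank $\mu_j$-almost everywhere, because $\mu_j$ is atomless. By (7) and monotone convergence, each $\Pi$ satisfies (4) with $\gamma=1/2$ and some $\delta$. The same inequality holds for nearby projections with $\delta/2$. Compactness gives a common $\delta$.

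Now invert the triangular factorization, using Cramer's rule for the $D_j^a(x_j)$. This expresses $W=(t_0-p(x))^{-1}$ as a finite sum of finite products of factors of three kinds:

- bounded operators;
- entries $Z$ of $\widehat B^a(x)^{-1}$, which satisfy $n_Z(w)\le C/w$ for $w\ge1$ by Proposition 2(b);
- operators $Z=(x_j-\sigma)^{-1}$ with $\sigma\in\mathbb C$, which satisfy $n_Z(w)\le\mathcal Q(1/w)$.

By (F2), there is an integer $k\ge1$ such that $n_W(w^k)\le C/w+C\mathcal Q(1/w)$ for large $w$. Since $\mu_p$ is atomless, $n_W(1/v)=\mu_p([t_0-v,t_0+v])$. Take $\theta=1/k$. ∎

**Proof of Theorem C(1).** For a compactly supported probability measure $\mu$, put
$$W_\mu(v)=(\mu\otimes\mu)\{(s,t):|s-t|\le v\}.$$
By Fubini's theorem, finite free entropy is equivalent to $\int_0^1W_\mu(v)\,dv/v<\infty$. Integrability at $0$ against $dv/v$ is unchanged by substitutions $v\mapsto Cv^\theta$.

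First suppose that $p$ involves at least two variables. We may assume that the set $\mathcal E$ of Theorem A is nonempty. Let $\mathcal E_w$ be its $w$-neighbourhood. By Theorem A and compactness of the support,
$$\rho(t)\le C\operatorname{dist}(t,\mathcal E)^{-\alpha}\tag{14}$$
for some $\alpha\ge1$. For $v\le w$, split the pairs $(s,t)$ according to whether $s\in\mathcal E_{2w}$. This gives
$$W_{\mu_p}(v)\le Cvw^{-\alpha}+\mu_p(\mathcal E_{3w})^2 .$$
Take $w=v^{1/(2\alpha)}$. Apply Lemma 5 and the inequality $\mathcal Q(v)^2\le\sum_jW_{\mu_j}(2v)$. For some $\theta>0$ and all small $v$, we get
$$W_{\mu_p}(v)\le Cv^\theta+C\sum_jW_{\mu_j}(2v^\theta).$$
The right side is integrable against $dv/v$.

It remains to treat $p=f(x_j)$, with $f$ of degree $k\ge1$. Partition $\mathbb R$ into half-open intervals $I$ of length $v$. Each $f^{-1}(I)$ is a disjoint union of at most $k$ intervals of length at most $Cv^{1/k}$. By the Cauchy–Schwarz inequality,
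$$W_{\mu_p}(v)\le3\sum_I\mu_p(I)^2\le3k\,W_{\mu_j}(Cv^{1/k}),$$
which is again integrable. ∎

**Proof of Theorem C(2).** By hypothesis, $\mathcal Q(v)$ is bounded by a constant times a positive power of $v$. Lemma 5 gives $\mu_p(\mathcal E_v)\le Cv^\theta$ for some $\theta>0$. By Theorem A, $\mu_p$ is absolutely continuous, and (14) yields
$$\int\rho^q\,dt\le C\int\operatorname{dist}(t,\mathcal E)^{-\alpha(q-1)}\,d\mu_p(t).$$
This is finite for $1<q<1+\theta/\alpha$. ∎
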